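\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{\textbf{Stability of Fourier Restriction on the Critical Line for Finite Type Surfaces in $\R^3$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all $L^p\to L^q$ Fourier extension estimates with $q>\max\{p,4\}$ for an arbitrary smooth surface of finite type in $\R^3$. Near a point of restriction height $h^r$, such an estimate holds if and only if
$$q\ge (h^r+1)p'.$$
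The critical line is included, and the constant is uniform under all sufficiently small $C^N$ perturbations of the surface. When $h^r\ge2$, this settles the whole range $p<q$. In particular, the non-endpoint $L^2$ theorem of Li, Wang and Wang for flat perturbations of $(\xi_2-\xi_1^m)^n$ extends to the endpoint and along the critical line beyond $p=2$. We first prove that Oberlin's convex set condition is sufficient, with no loss, for polynomial graphs. Taylor approximation and two estimates near multiple roots then give the smooth case.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $\phi$ be a smooth real function on an open set $D\subset\R^2$ containing the origin, normalized by $\phi(0)=0$ and $\nabla\phi(0)=0$. It is of \emph{finite type} if its Taylor series at the origin is nonzero. Put $\Gamma_\phi(\xi)=(\xi,\phi(\xi))$ and
\[
 \E_{\phi,U}f(x)=\int_U e^{ix\cdot\Gamma_\phi(\xi)}f(\xi)\dd\xi,\qquad x\in\R^3 .
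\]
We ask when $\E_{\phi,U}$ maps $L^p(U)$ to $L^q(\R^3)$ for a small neighborhood $U$ of the origin, and whether the bound survives a perturbation of $\phi$.

For $p=2$, Ikromov and M\"uller \cite{IMbook,IMI} found the range $q\ge 2h^r(\phi)+2$. Here $h^r$ is their restriction height, which we take to be Varchenko's height $h$ when some linear coordinate system is adapted. In the remaining case their proof needs a factorization hypothesis, Condition (R), and M\"uller asked whether it can be dropped \cite[Section 6]{Problems}. Li, Wang and Wang \cite{LWW} treated the test family
\begin{equation}\label{eq:model}
 \phi(\xi)=(\xi_2-\xi_1^m)^n+R(\xi),\qquad m,n\ge2,\quad R\text{ flat at }0,
\end{equation}
and some variants. They proved the $L^2\to L^q$ estimate for
\[
 q>q_c=\max\Big\{2+\frac{2mn}{m+1},\,2n\Big\}
\]
on a neighborhood depending on $R$.

For $p>2$, the sharp results on degenerate surfaces that we know of concern special classes. These include mixed homogeneous surfaces \cite{FU}, cones over curves of finite type \cite{Bu}, and sums of two convex functions of one variable \cite{BMV,SS}. For nonvanishing curvature, the diagonal estimate for $q>3$ in the elliptic case is given in the preprint \cite{OA}. The hyperbolic case is known for $q>22/7$ \cite{GLX}, with the critical line under a mild type condition \cite{CS}.

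\subsection{Main results}

Given local coordinates $y$ at the origin and $a\ge1$, let $\nu_{y,a}(G)$ be the least value of $i+aj$ over the monomials $y_1^iy_2^j$ in the Taylor series of $G$. Varchenko's height is $h(G)=\sup_{y,a}\nu_{y,a}(G)/(1+a)$. Define
\begin{equation}\label{eq:s}
 s(\phi)=\sup_{\ell_1,\ell_2}h(\ell_1\ell_2\phi),
\end{equation}
where $\ell_1,\ell_2$ range over pairs of independent linear forms on $\R^2$.

\begin{theorem}\label{thm:main}
Let $\phi_0$ be smooth and of finite type, and let $s=s(\phi_0)$. Then $s=h^r(\phi_0)+1$, and there is a neighborhood $U\Subset D$ of the origin with the following property. If
\begin{equation}\label{eq:range}
 1\le p<q\le\infty,\qquad q>4,\qquad q\ge sp',
\end{equation}
then there are $N$, $\varepsilon>0$ and $C$ such that
\begin{equation}\label{eq:main}
 \norm{\E_{\phi,U}f}_{L^q(\R^3)}\le C\norm f_{L^p(U)}
\end{equation}
for every real $\phi\in C^N(D)$ with $\norm{\phi-\phi_0}_{C^N(D)}\le\varepsilon$. Conversely, if \eqref{eq:main} holds for $\phi_0$ on some neighborhood of the origin, then $q\ge sp'$.
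\end{theorem}

The conditions $p<q$ and $q\ge sp'$ imply $q>s+1$. Hence $q>4$ is automatic when $h^r\ge2$, and the theorem then describes the whole range $p<q$. The hypothesis $p<q$ cannot be omitted: for $\phi_0=\xi_2^2$ we have $s=3$, and the estimate fails at $p=q=4$. When $h^r<2$ we do not treat $s+1<q\le4$; for $h^r=1$ that range is the restriction conjecture itself.

The case $p=2$ shows that Condition (R) is not needed (for $s=2$ this is the Stein--Tomas theorem). For \eqref{eq:model} one has $2h^r+2=q_c$ by \cite[Example 1.6]{IMI}, which gives the following improvement of \cite[Theorem 1.1]{LWW}.

\begin{corollary}
Let $\phi$ be given by \eqref{eq:model}, let $U$ be a small neighborhood of the origin, and let $p<q$. If $n=2$, assume also that $q>4$. Then $\E_{\phi,U}:L^p\to L^q$ is bounded if and only if $q\ge q_cp'/2$. The bounds, including $L^2\to L^{q_c}$, are uniform under small $C^N$ perturbations, flat or not.
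\end{corollary}

\subsection{A uniform theorem for polynomial phases}

The main step is a converse to the Knapp example. Condition \eqref{eq:oberlin} below is due to Oberlin \cite{Ob1}.

\begin{theorem}\label{thm:poly}
Let $s>2$. Let $P$ be a real polynomial of degree at most $N$, and let $\Omega\subset\R^2$ be a bounded semialgebraic set of complexity at most $N$. Suppose that
\begin{equation}\label{eq:oberlin}
 |\{\xi\in\Omega:\Gamma_P(\xi)\in K\}|\le A|K|^{1/s}\qquad\text{for every convex body }K\subset\R^3 .
\end{equation}
If $q=sp'$ and $q>\max\{p,4\}$, then $\norm{\E_{P,\Omega}}_{L^p\to L^q}\le C_{N,s,q}A^{1/p'}$.
\end{theorem}

\subsection{Structure of the proof}

Section~\ref{sec:strip} contains two estimates near multiple roots. The first is a slicing argument of the kind used by Drury and Guo \cite{DG}. The second starts from the shell decomposition of \cite{LWW}, but uses mixed norms in place of decoupling and has no loss.

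Section~\ref{sec:loss} proves Theorem~\ref{thm:poly} with a small loss, and Section~\ref{sec:removal} removes it. Locating near-extremizers in a few boxes and then separating the boxes is a strategy used by Stovall \cite{St} for the hyperbolic paraboloid; see also \cite{CS}. Here the boxes come from Guth's visibility lemma \cite{Gu}, in the form given by Gressman \cite{Gr}.

Section~\ref{sec:taylor} verifies \eqref{eq:oberlin} for Taylor polynomials by applying Karpushkin's theorem to the products in \eqref{eq:s}. It then treats smooth phases on small squares, adapting Tao's sparse ball argument \cite{Tao}. Section~\ref{sec:global} sums the squares. Section~\ref{sec:nec} proves necessity and identifies $s$ with $h^r+1$.

\subsection{Notation}

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on fixed parameters, and $A\approx B$ if $A\lesssim B\lesssim A$. A function is \emph{nearly constant} if it vanishes identically or its modulus is comparable to a constant. Set $q_0=\max\{4,s+1\}$. We shall prove the estimates
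\begin{equation}\label{eq:RW}
 |\{|\E f|>\lambda\}|\lesssim\lambda^{-q}|F|^{q-s},\qquad |f|\le\mathbf 1_F,\quad q_0<q<\infty .
\end{equation}
They are restricted weak type bounds on the line $q=sp'$. Since $p<q$ there, Marcinkiewicz interpolation gives the strong type. With $\delta=|F|$ and $\lambda=\delta/\Lambda$, the right side of \eqref{eq:RW} is $\Lambda^q\delta^{-s}$. We may always assume that $\Lambda$ exceeds a large constant.

A \emph{box} is a set $\{\xi\in\mathcal R,\ |\xi_3-\ell(\xi)|\le d\}$, with $\mathcal R$ a rectangle and $\ell$ affine. By John's theorem, each convex body lies in a box of comparable volume whose base is comparable to its projection.

All semialgebraic objects have bounded complexity. We use the Tarski--Seidenberg theorem and analytic cell decomposition \cite{BCR}, and the preparation theorem \cite{DS}. The latter says that the domain of a semialgebraic function $u(t,y)$ splits into $O(1)$ cells on which
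\begin{equation}\label{eq:prep}
 |u|\approx c(t)|y-\theta(t)|^r ,
\end{equation}
where $c,\theta$ are semialgebraic, $y-\theta$ has a fixed sign, and $r$ lies in a fixed finite set. The \emph{Whitney intervals} of $I$ partition $I$ and have lengths comparable to their distances from $\partial I$. By the one-variable case of \eqref{eq:prep}, after cutting its domain at $O(1)$ points, a semialgebraic function is nearly constant on each Whitney interval.

\section{Uniform strip estimates}\label{sec:strip}

In this section $s\ge3$ is an integer and $s+1<q<\infty$. No bounds on derivatives of $\phi$ in $\xi_1$ are needed.

\begin{proposition}\label{prop:straight}
Let $V$ be a measurable set whose vertical slices are intervals. Suppose that $|\partial_2^{s-1}\phi|\ge\sigma(\xi_1)>0$ on $V$, where $\sigma$ is defined on the projection of $V$ and $|\{\sigma\le\tau\}|\lesssim\tau^{1/(s-1)}$ for all $\tau>0$. Then \eqref{eq:RW} holds for $F\subset V$.
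\end{proposition}

\begin{proposition}\label{prop:curved}
Consider strips $V_i=\{\xi_1\in I_i,\ |\xi_2-\theta_i(\xi_1)|\le w_i\}$ such that
\[
 \partial_2^{s-1}\phi(u,\theta_i(u))=0,\qquad |\theta_i''|\ge\kappa_i,\qquad
 |\partial_2^s\phi|\ge\sigma_i\text{ on }V_i,\qquad |I_i|^{s-3}\lesssim\sigma_i\kappa_i .
\]
Assume that $O(1)$ of the intervals $I_i$ have length in any given dyadic range, and that there is only one strip if $s=3$. Then \eqref{eq:RW} holds for $F\subset\bigcup_iV_i$.
\end{proposition}

\begin{lemma}\label{lem:planar}
Let $k\ge2$ and $k+2<q<\infty$. Let $(a,b)$ be sufficiently close to $(q,q)$, and let $1/p'=1/a+k/b$. If $\theta\in C^k(I)$ and $|\theta^{(k)}|\ge\kappa$ on the interval $I$, then
\[
 \Big\|\int_Ie^{i(y_1u+y_2\theta(u))}g(u)\dd u\Big\|_{L^b_{y_2}L^a_{y_1}}\lesssim\kappa^{-1/b}\norm g_p ,
\]
uniformly in $I$ and $\theta$.
\end{lemma}

\begin{proof}
We may take $\kappa=1$. For convex curves and $q=3p_1'>4$, Sj\"olin's theorem \cite{Sj} bounds the $L^q$ norm by $C_q\norm{|\theta''|^{-1/q}g}_{p_1}$. This is the case $a=b$ when $k=2$. For $k>2$, the function $\theta''$ has at most $k-2$ zeros and $|\{|\theta''|\le\tau\}|\lesssim\tau^{1/(k-2)}$. For $|g|\le\mathbf 1_F$ and $q>k+1$, Sj\"olin's bound is therefore $O(|F|^{1-(k+1)/q})$. Marcinkiewicz interpolation gives the case $a=b>k+2$.

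The estimate also holds for $(a,b)=(2,\infty)$, by Plancherel's theorem. It holds for $(a,b)=(\infty,2k)$ by $TT^*$, van der Corput's lemma and the Hardy--Littlewood--Sobolev inequality. Complex interpolation completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:straight}]
Let $q=sp'$, and write $\E f=\int e^{ix_1u}G(u,x_2,x_3)\dd u$. We have $\sigma^{-1/q}\in L^{q/(s-1),\infty}$ and $p<q$. The Hausdorff--Young and H\"older inequalities in Lorentz spaces give
\[
 \norm{\E f}_{L^q_{x_1}}\lesssim\norm G_{L^{q',p}_u}\lesssim\norm{\sigma^{1/q}G}_{L^p_u}.
\]
Take the $L^q$ norm in $(x_2,x_3)$, and apply Minkowski's inequality and Lemma~\ref{lem:planar} with $k=s-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curved}]
We may assume that $\sigma_i,\kappa_i$ are powers of $2$. Partition $F$ into sets $F_j$ as follows: first according to the strip, then by the sign and dyadic size $\rho$ of $v=\xi_2-\theta_i(\xi_1)$, and then by the dyadic size $w$ of the measure of the vertical slice. Let $r$ be the dyadic size of the measure of the projection of $F_j$. Then $|F_j|\approx rw$ and $r\lesssim|I_i|$. Put $f_j=f\mathbf 1_{F_j}$.

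\medskip\noindent\emph{1. One piece.} Let $a,b,c$ be close to $q$, and set
\begin{align*}
 G(u,y,x_3)&=\int e^{i(yv+x_3\phi(u,\theta_i(u)+v))}f_j(u,\theta_i(u)+v)\dd v,\\
 \widetilde G(x,y)&=\int e^{i(x_1u+x_2\theta_i(u))}G(u,y,x_3)\dd u .
\end{align*}
Then $\E f_j(x)=\widetilde G(x,x_2)$. The frequencies of $\widetilde G$ in $y$ are $O(\rho)$, so Bernstein's inequality gives
\[
 \norm{\E f_j}_{L^a_{x_1}}^b\lesssim\rho\int\norm{\widetilde G(x,y)}^b_{L^a_{x_1}}\dd y .
\]
Integrate in $x_2$ and apply Lemma~\ref{lem:planar} with $k=2$ and $1/p_1'=1/a+2/b$. Since $p_1<\min\{b,c\}$, Minkowski's inequality gives
\[
 \norm{\E f_j}_{L^c_{x_3}L^b_{x_2}L^a_{x_1}}\lesssim(\rho/\kappa_i)^{1/b}\norm G_{L^{p_1}_uL^c_{x_3}L^b_y}.
\]
On the shell, $|\partial_2^{s-1}\phi|\gtrsim\sigma_i\rho$. Lemma~\ref{lem:planar} with $k=s-1$ now yields
\begin{equation}\label{eq:mixed}
 \norm{\E f_j}_{L^cL^bL^a}\lesssim|F_j|\,X_1^{1/a}X_2^{1/b}X_3^{1/c},\qquad
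 X=\Big(\frac1r,\ \frac{\rho}{\kappa_ir^2w},\ \frac1{\sigma_i\rho w^{s-1}}\Big).
\end{equation}
By hypothesis, $X_1X_2X_3\lesssim|F_j|^{-s}(r/|I_i|)^{s-3}$.

\medskip\noindent\emph{2. Summation.} For $X\in(2^{\mathbb Z})^3$, let $u_X$ be the sum of the $\E f_j$ with this value of $X$. Let $c_X$ be the supremum of the corresponding $|F_j|^{1-s/q}$. The pair $(X,i)$ determines $r,\rho,w$, and $\sum_i(r/|I_i|)^{(s-3)/q}\lesssim1$, the sum being over $|I_i|\gtrsim r$. Hence \eqref{eq:mixed} gives
\[
 \norm{u_X}_{L^cL^bL^a}\lesssim c_XX_1^{1/a-1/q}X_2^{1/b-1/q}X_3^{1/c-1/q}.
\]
By H\"older's inequality, $\norm{u_Xu_{X'}}_{q/2}\lesssim c_Xc_{X'}e^{-\epsilon|\log X-\log X'|}$ for some $\epsilon>0$. Let $k=\lceil q\rceil$, and expand the right side of $|\sum u_X|^q\le(\sum|u_X|^{q/k})^k$. In each product, apply the last bound to the two most distant indices. Summing the geometric series gives
\[
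 \norm{\E f}_q^q\lesssim\sum_Xc_X^q\le\sum_j|F_j|^{q-s}\le|F|^{q-s},
\]
because $q-s>1$.
\end{proof}

\section{Polynomial graphs: an estimate with a small loss}\label{sec:loss}

In this section and the next we assume the hypotheses of Theorem~\ref{thm:poly} and write $\Gamma=\Gamma_P$, with domain $\Omega$. Multiplying $P$ by $A^s$, we may take $A=1$. We may also assume $|\Omega|>0$, so that $P$ is not affine.

\begin{proposition}\label{prop:loss}
Let $q>q_0$ and $\eta>0$. For each convex body $K$ and each $R\ge2$ there is a set $Z$ with $|Z|\le|K|^{1/s}/R$ such that
\[
 \norm{\E f}_{q,\infty}^q\lesssim_\eta R^\eta|F|^{q-s}\qquad\text{whenever }|f|\le\mathbf 1_F,\quad F\subset\Gamma^{-1}(K)\setminus Z .
\]
\end{proposition}

\subsection{The estimate on a regular chart}

Let $\Phi:[-1,1]^2\to\Omega$ be semialgebraic and injective, with nearly constant nonzero Jacobian. Suppose that the first component of $\Phi(t,v)$ is an affine function of $t$. For $\gamma=\Gamma\circ\Phi$ and $i,j\in\{t,v\}$, consider
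\begin{equation}\label{eq:list}
 \II_{ij}=\det(\gamma_t,\gamma_v,\gamma_{ij}),\quad \mathcal K=\det\II,\quad
 T=\det(\gamma_t,\gamma_{tt},\gamma_{ttt}),\quad \det(\gamma_t,\gamma_v,\gamma_{ttt}).
\end{equation}
We call $\Phi$ a \emph{regular chart} if $\gamma$ extends holomorphically to the bidisc of radius $8$ and all the functions \eqref{eq:list} are nearly constant there.

\begin{lemma}\label{lem:chart}
Estimate \eqref{eq:RW} holds when $F$ lies in the image of a regular chart.
\end{lemma}

\begin{proof}
Let $\E_\gamma$ be the extension operator of $\gamma$ with the measure $\mathrm dt\dd v$, and let $\mathcal A=\sup_K|\gamma^{-1}(K)|^s/|K|$. By \eqref{eq:oberlin} and the condition on the Jacobian, it suffices to prove
\begin{equation}\label{eq:chart}
 \norm{\E_\gamma f}_{q,\infty}^q\lesssim\mathcal A|F|^{q-s},\qquad |f|\le\mathbf 1_F,\quad F\subset[-1,1]^2 .
\end{equation}
This inequality is invariant under affine maps of $\R^3$.

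\medskip\noindent\emph{1. Normalization.} By John's theorem we may assume that the convex hull of $\gamma([-1,1]^2)$ is comparable to the unit ball, and that the first coordinate of $\gamma$ is $t$. An algebraic function of bounded degree, holomorphic for $|z|<8$, satisfies $\sup_{|z|\le4}|g|\lesssim\sup_{[-1,1]}|g|$; see \cite{RY}. Applying this in each variable shows that $\gamma$ is bounded on the bidisc of radius $4$.

It follows that $|\II(0)|+|T(0)|\gtrsim1$. Otherwise a limit of such maps would be nonplanar, with $\II\equiv0$ and $T\equiv0$. But the first identity forces planarity if $\gamma_v\not\equiv0$, and the second does so if $\gamma_v\equiv0$.

If $|\II(0)|\gtrsim1$ (Case 1), put $r=1$. Otherwise $|T|\approx1$ (Case 2), and we can write
\[
 \gamma_v=\alpha\gamma_{tt}+\beta\gamma_{ttt}
\]
with $\alpha,\beta$ holomorphic and nearly constant. Put $a=|\alpha(0)|+|\beta(0)|\lesssim1$ and $b=|\beta(0)|$, and choose $r\le1$ with $r^3\approx\max\{a^{3/2},b\}$. Cauchy's estimates give
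\begin{equation}\label{eq:II}
 \II_{tt}=-\beta T,\qquad \det(\gamma_t,\gamma_v,\gamma_{ttt})=\alpha T,\qquad \II_{tv}=\alpha^2T+O(ab).
\end{equation}

\medskip\noindent\emph{2. A sublevel estimate.} Let $z=(t,v)$ and $z'=(t',v')$ lie in a square of small fixed size, and put $H(z')=\det(\gamma_t(z),\gamma_v(z),\gamma(z'))$. We claim that
\begin{equation}\label{eq:sublevel}
 |\{z':|\nabla H(z')|\le\tau\}|\lesssim\tau/r^3 .
\end{equation}
Note that $\nabla H(z)=0$ and $\nabla^2H(z)=\II(z)$. In Case 1, some second derivative of $H$ has size $1$ throughout the square, and \eqref{eq:sublevel} follows.

In Case 2, all derivatives of $H$ are $O(a)$, and those involving $v'$ are $O(a^2)$. Fix a small constant $c_1$. If $b\ge c_1a$, then $|H_{tt}|\approx b\gtrsim r^3$ on the square, which suffices. If $b<c_1a$, then \eqref{eq:II} gives $|H_{ttt}|\approx a$ and $|H_{tv}|\approx a^2$. Let $\kappa\approx r^3$. The part of $\{|H_t|\le\tau\}$ where $|H_{tt}|\ge\kappa$ has area $O(\tau/\kappa)$. In the remaining part, $t'$ lies in an interval of length $O(\kappa/a)$.

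Fix a large constant $C_1$. If $b\le C_1a^{3/2}$, the remaining part has area $O(a^{1/2}\tau/a^2)=O(\tau/r^3)$. If $b>C_1a^{3/2}$, take $\kappa$ to be a small multiple of $b$. At a point of the remaining part, $|H_{tt}(t',v)|$ is then a small fraction of $|H_{tt}(t,v)|\approx b$. Integrating the monotone function $H_{tt}$ from $t$ to $t'$ gives $|H_t(t',v)|\gtrsim b^2/a$. Since $b^2/a>C_1^2a^2$, also $|H_t(z')|\gtrsim b^2/a$. So this part is empty unless $\tau\gtrsim b^2/a$, and then its area is $O(b/a)=O(\tau/b)$. This proves \eqref{eq:sublevel}.

\medskip\noindent\emph{3. Three extension estimates.} Writing $|\mathcal K|$ for $|\mathcal K(0)|$, we have
\begin{equation}\label{eq:three}
 \norm{\E_\gamma f}_q^q\lesssim
 \begin{cases}
 |\mathcal K|^{-1/2}|F|^{q-2},&q\ge4,\\
 r^{-3}|F|^{q-3},&q>4,\\
 |F|^{q-6},&q>7 .
 \end{cases}
\end{equation}
For the first bound we use Oberlin's theorem \cite{Ob2}. It states that $\norm{\widehat{\mathbf 1_F\mu}}_4\lesssim\mu(F)^{1/2}$ for the affine surface measure $\mu$ of a polynomial graph, with a constant depending only on the degree. This statement is affinely invariant, and here $\mathrm d\mu=|\mathcal K|^{1/4}\dd t\dd v$. By Plancherel's theorem, the $L^4$ norm does not decrease when $f$ is replaced by a majorant. Larger $q$ follow from $|\E_\gamma f|\le|F|$.

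For the second bound we may assume that $F$ lies in one small square. The function $(\E_\gamma f)^2$ is the Fourier transform of the image of $f\otimes f$ under $(z,z')\mapsto\gamma(z)+\gamma(z')$. Fix $v'$ where $|H_t|\ge|H_v|$, and fix $t'$ elsewhere. In the other three variables this map has Jacobian comparable to $|\nabla H|$, and it has bounded multiplicity where the Jacobian is nonzero. With $\rho=(q/2)'<2$, the Hausdorff--Young inequality and \eqref{eq:sublevel} give
\[
 \norm{\E_\gamma f}_q^{2\rho}\lesssim\iint_{F\times F}|\nabla H|^{1-\rho}\lesssim r^{-3(\rho-1)}|F|^{3-\rho},
\]
as required.

In Case 1 the third bound follows from the second. In Case 2 the curves $t\mapsto\gamma(t,v)$ have bounded derivatives and $|T|\approx1$. Drury's theorem \cite{Dr,BOS} gives their $L^p\to L^q$ extension estimates for $q=6p'>7$, uniformly in $v$. Integrating in $v$ proves the bound.

\medskip\noindent\emph{4. Matching convex sets.} Taking geometric means in \eqref{eq:three}, we see that \eqref{eq:chart} follows from
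\[
 \mathcal A\gtrsim1\ \ (s\ge6),\qquad \mathcal A\gtrsim r^{s-6}\ \ (3\le s\le6),\qquad
 \mathcal A\gtrsim|\mathcal K|^{-(3-s)/2}r^{-3(s-2)}\ \ (s<3).
\]
The first is obtained by testing the whole chart. In Case 1, let $\tilde\gamma=\gamma$. In Case 2, let $\tilde\gamma(t,v)$ be the coordinate vector of $\gamma(rt,v)-\gamma(0)$ in the basis $(r\gamma_t,r^2\gamma_{tt},r^3\gamma_{ttt})(0)$. In the basis $(\gamma_t,\gamma_{tt},\gamma_{ttt})(0)$, the coordinates of $\gamma_v(rt,v)$ are $O(a)=O(r^2)$, and the third is $O(a(r+a)+b)=O(r^3)$. Thus $\tilde\gamma$ is bounded on the bidisc of radius $3$, and $\mathcal A\gtrsim r^{s-6}$.

Let $s<3$. By \eqref{eq:II} and the choice of $r$, the matrix $\II$ of $\tilde\gamma$ has size $1$ at the origin. Its determinant is nearly constant, of size $k=r^{-8}|\mathcal K|\lesssim1$. In suitable coordinates, a fixed portion of this surface is therefore the graph of a function $\varphi(x,y)$ with bounded derivatives, $\nabla\varphi(0)=0$ and $|\varphi_{yy}|\approx1$. Moreover $\Delta=\det D^2\varphi/\varphi_{yy}$ and its gradient are $O(k)$. Define $\theta$ by $\varphi_y(x,\theta(x))=0$. Differentiation gives
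\[
 \theta''=-\Delta_y/\varphi_{yy},\qquad \big(\varphi(x,\theta(x))\big)''=\Delta .
\]
Hence the graph over $|y-\theta(x)|\lesssim k^{1/2}$ lies in a convex set of volume $O(k^{3/2})$; compare \cite{LY}. Therefore $\mathcal A\gtrsim r^{s-6}k^{(s-3)/2}$, which is the third bound. If $\mathcal K\equiv0$, the same argument with arbitrarily small $k$ gives $\mathcal A=\infty$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:loss}]
Let $\mathfrak a=|K|^{1/s}$, and let $l$ be the length of the projection of $K$ to the first axis. Fix a large integer $k$ and put $L=R^{1/k}$. We describe an operation on semialgebraic sets $Y\subset\Gamma^{-1}(K)$.

Up to a null set, $Y$ is a union of $O(1)$ cells $\{\xi_1\in I,\ 0<\xi_2-\theta(\xi_1)<w(\xi_1)\}$, with $\theta,w$ analytic and $w$ monotone. The part where $w\le\mathfrak a/(Rl)$ has area at most $\mathfrak a/R$. The part where $w\ge R^s\mathfrak a/l$ lies over an interval of length at most $l/R^s$. The portion of $K$ over that interval has volume $O(|K|/R^s)$, so this part has area $O(\mathfrak a/R)$ as well. Discard both parts. Cut the rest into $O(\log R)$ cells on which $w$ is nearly constant. Parametrize each by the unit square, taking $\xi_1$ affine in $t$ and $\xi_2=\theta+vw$.

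On such a square, the components of $\gamma$ and the functions \eqref{eq:list} satisfy irreducible polynomial equations $\sum_ia_i(t,v)g^i=0$ of bounded degree. Let $\Delta$ be the product of all their nonzero coefficients and discriminants. Call a point \emph{bad} if it lies within $C/L$ of the boundary of the square or of a complex zero of $\Delta$. The bad set is semialgebraic and has area $O(1/L)$. Indeed, near a zero we have $|\partial_e^j\Delta|\gtrsim L^j|\Delta|$ for some $j\ge1$ and some $e$ in a fixed finite set of directions. On almost every line in direction $e$, this holds on a set of length $O(1/L)$.

Cover the other points by $O(L^2)$ squares of side $2/L$ such that $\Delta\ne0$ on the concentric bidiscs of radius $16/L$. Our functions continue holomorphically to these bidiscs. Factoring along complex lines shows that each $a_i$ is nearly constant on the bidisc of half the radius. At each point two terms $|a_ig^i|$ are comparable, so by continuity $g$ is nearly constant too. These squares therefore define regular charts.

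Start with $Y=\Gamma^{-1}(K)$, and repeat the operation on the image of each bad set, for $k$ rounds. We obtain $O(R^{2/k}(\log R)^k)$ regular charts. They cover $\Gamma^{-1}(K)$ except for a set of area $O(\mathfrak a(\log R)^k/R)$. Replace $R$ by $CR^2$, apply Lemma~\ref{lem:chart} to each chart, and take $k$ large.
\end{proof}

\section{Polynomial graphs: removal of the loss}\label{sec:removal}

The key point is the following inverse statement. It will matter later that its exponents do not depend on $N$.

\begin{proposition}\label{prop:inverse}
There is an absolute constant $C$ such that the following holds for $\Lambda\ge\Lambda_0(N,s)$. Suppose that $|f|\le\mathbf 1_F$, $|F|\le\delta$ and $|\{|\E f|>\delta/\Lambda\}|>\delta^{-s}/\Lambda$. Then there is an ellipsoid $K$ with
\[
 |K|=\Lambda^C\delta^s,\qquad |F\cap\Gamma^{-1}(K)|\ge\Lambda^{-C}\delta .
\]
\end{proposition}

Apply this repeatedly to an arbitrary $f$ with $|f|\le\mathbf 1_F$ and $|F|\le\delta$. We obtain a partition $F=F_0\cup\dots\cup F_M$ such that, with $f_i=f\mathbf 1_{F_i}$,
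\begin{equation}\label{eq:decomp}
\begin{gathered}
 M\le\Lambda^C,\qquad |\{|\E f_0|>\delta/\Lambda\}|\le\delta^{-s}/\Lambda,\\
 \Gamma(F_i)\subset K_i,\qquad |K_i|=\Lambda^C\delta^s\qquad(i\ge1).
\end{gathered}
\end{equation}

\subsection{Thin sets}

A centered ellipsoid $K$ is the unit ball of a Euclidean norm. Call $F'\subset\Omega$ \emph{$K$-thin} if, in this norm, $\Gamma(F')$ has area $O(1)$ and $\Gamma(F'\cap\mathcal C)$ has length $O(\deg\mathcal C)$ for every algebraic curve $\mathcal C\subset\R^2$. By Crofton's formula, $F'$ is $K$-thin if $\Gamma(F')$ lies in a translate of $K$.

\begin{lemma}\label{lem:thin}
Given $K$ and $L\ge2$, there is a union $W$ of $O(1)$ translates of $L^{12}K$ such that $|F'\setminus\Gamma^{-1}(W)|\lesssim|K|^{1/s}/L$ for every $K$-thin set $F'$.
\end{lemma}

\begin{proof}
Choose linear coordinates in which $K$ is the unit ball. Let $\mu$ be the image of $|K|^{-1/s}\mathbf 1_\Omega\dd\xi$ on the surface. Then $\mu(K')\lesssim|K'|^{1/s}$ for convex $K'$. The part of the surface where $\mu$ has density at most $1/L$ with respect to area contributes $O(1/L)$ to $\mu(\Gamma(F'))$.

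Up to a null set, the remaining part is a union of $O(1)$ semialgebraic graphs of bounded slope over open subsets of the coordinate planes. If such an open set contains a disc of radius $R\ge1$, then $R^2/L\lesssim R^{3/s}\le R^{3/2}$, so $R\lesssim L^2$. Hence each graph lies within $O(L^2)$ of its frontier, which is a semialgebraic curve. Cut the frontiers into $O(1)$ arcs, each parametrized by one coordinate $t$, with the other coordinates having bounded monotone derivatives. Put the $O(L^2)$-neighborhoods of the endpoints into $W$.

Consider the part of the surface within $O(L^2)$ of one arc. Planes are $\mu$-null. So, after splitting into $O(1)$ pieces, we may parametrize this part by $t$ and another coordinate $y$. Apply \eqref{eq:prep} to the density of $\mu$ in these parameters. Changing the sign of $y$ if necessary, we obtain cells
\[
 t\in I,\quad a(t)<y-\theta(t)<b(t),\qquad \mathrm d\mu\approx c(t)(y-\theta(t))^r\dd t\dd y,\qquad a\ge0 .
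\]
We may assume $b\ge2a$: where $b<2a$, replace $\theta$ by $\theta+a$ and $r$ by $0$. We may also assume that $a,b,c$ are nearly constant on each Whitney interval $J$ of $I$. Then the mass of the cell per unit of $t$ is comparable on $J$ to a number $m_J$.

Each curve $y=\theta(t)+v$ meets $\Gamma(F')$ in length $O(1)$. Integrating in $v$, we find that the part of the cell over $J$ contributes $O(m_J)$ to $\mu(\Gamma(F'))$.

If $|J|\ge1$, then $J$ has a subinterval of length $|J|^{1/2}$ on which the slope of the arc varies by $O(|J|^{-1/2})$. Over it, the cell lies in a convex tube of volume $O(L^4|J|^{1/2})$. Hence $m_J\lesssim L^2|J|^{-1/4}$, and the intervals with $|J|\ge L^{12}$ contribute $O(1/L)$ in total. The other intervals lie within $O(L^{12})$ of $\partial I$, and we put the corresponding parts into $W$.
\end{proof}

\subsection{Proof of the inverse statement}

We use the visibility lemma in the following form, which is \cite[Lemma 1]{Gr} applied to $\psi=\mathbf 1_G$. Let $G\subset\R^3$ be a bounded Borel set of positive measure. After a null set is deleted from $G$, there is a Borel family of Euclidean norms $\norm\cdot_\zeta$, $\zeta\in G$, with these two properties. The unit balls $B_\zeta$ have volume comparable to $|G|$. For every polynomial map $\pi$ from $\R^3$ to $\R$ or $\R^2$, the set of regular zeros of $\pi$ in $G$ has area, respectively length, $O(\prod_i\deg\pi_i)$ in this metric.

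\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
Choose a subset $S$ of the level set with measure $V=\delta^{-s}/\Lambda$. Write $|\E f|^7=u\,(\E f)^7$ with $|u|=1$, and put $g(\zeta)=\int_Su(x)e^{ix\cdot\zeta}\dd x$. Let $\Sigma=\Gamma(\xi^1)+\dots+\Gamma(\xi^7)$. Then $|g|\le V$, $\norm g_2^2\approx V$, and
\[
 \int_{F^7}|g(\Sigma)|\ge\int_S|\E f|^7\ge V\delta^7\Lambda^{-7}.
\]
The bounded open set $G=\{|g|>V/(2\Lambda^7)\}$ and the symmetric set $\Pi=F^7\cap\{\Sigma\in G\}$ therefore satisfy
\[
 |G|\lesssim\Lambda^{15}\delta^s,\qquad |\Pi|\ge\delta^7/(2\Lambda^7).
\]
Apply the visibility lemma to $G$. Deleting a null set from $G$ does not change $|\Pi|$, since $\Sigma$ is a submersion almost everywhere. Let $\Pi_\xi$ be the slice of $\Pi$ at $\xi^1=\xi$, and define
\[
 N_\xi(v)=\delta^{-6}\int_{\Pi_\xi}\norm{d\Gamma_\xi v}_\Sigma,\qquad
 J(\xi)=\delta^{-6}\int_{\Pi_\xi}\norm{\partial_1\Gamma(\xi)\wedge\partial_2\Gamma(\xi)}_\Sigma .
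\]
Apply the visibility bounds to translates of the graph and of algebraic curves on it. By Fubini's theorem,
\begin{equation}\label{eq:avg}
 \int_FJ\lesssim1,\qquad \int_{F\cap\mathcal C}N_\xi(\mathrm d\xi)\lesssim\deg\mathcal C .
\end{equation}
In particular, for almost every $\xi$ with $|\Pi_\xi|>0$, $N_\xi$ is a norm and $0<J(\xi)<\infty$. Choose $N_\xi$-unit vectors $v_1,v_2$ of maximal determinant, measurably in $\xi$. Put
\[
 X_k(\xi)=d\Gamma_\xi v_k\quad(k=1,2),\qquad Y(\xi)=\partial_1\Gamma(\xi)\wedge\partial_2\Gamma(\xi)/J(\xi).
\]
Each of the $21$ functions $\norm{X_k(\xi^i)}_\Sigma$ and $\norm{Y(\xi^i)}_\Sigma$ has integral at most $\delta^7$ over $\Pi$. So all of them are at most $M_0=100\Lambda^7$ on a symmetric set $\Pi'\subset\Pi$ with $|\Pi'|\ge|\Pi|/2$.

Among finitely many vectors in a three-dimensional space, one can choose at most three so that all the others are combinations of them with coefficients in $[-1,1]$. Do this for the vectors $X_k(\xi^i)$, and again for the bivectors $Y(\xi^i)$. At least one of the seven indices is not used. By symmetry, the index $7$ is redundant in this sense on at least one seventh of $\Pi'$. Fix $\xi^1,\dots,\xi^6$ so that the set $F'$ of the corresponding $\xi^7$ has measure $\gtrsim\delta\Lambda^{-7}$.

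Let $\zeta$ be the value of $\Sigma$ for one such $\xi^7$, and put $K=3M_0B_\zeta$. Then $|K|\lesssim\Lambda^{36}\delta^s$. For every $\xi\in F'$, the $K$-norms of $X_1(\xi)$, $X_2(\xi)$ and $Y(\xi)$ are at most $1$. In particular $\norm{d\Gamma_\xi v}_K\le2N_\xi(v)$. By \eqref{eq:avg}, $F'$ is $K$-thin. Lemma~\ref{lem:thin} with $L=\Lambda^{26}$ shows that one translate of $L^{12}K$ contains the image of a fixed fraction of $F'$. Enlarge this translate to the required volume.
\end{proof}

\subsection{Separation and clustering}

For centrally symmetric convex bodies of equal volume, let $d(K,K')$ be the least $d\ge0$ such that $K\subset e^dK'$ and $K'\subset e^dK$ after both are centered at the origin. This is a pseudometric. The next lemma holds for any phase.

\begin{lemma}\label{lem:shape}
For $i=1,2$, suppose that $|f_i|\le\mathbf 1_{F_i}$, $|F_i|\le\delta$ and $\Gamma(F_i)\subset K_i$, where $|K_1|=|K_2|$. If $\lambda\le\delta$ and $|\{|\E f_i|>\lambda/2\}|\le V$, then
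\[
 |\{|\E f_1|>\lambda\}\cap\{|\E f_2|>\lambda\}|\lesssim(\delta/\lambda)^6V^2|K_1|\,e^{-d(K_1,K_2)/2}.
\]
\end{lemma}

\begin{proof}
Let $K_i^\circ$ be the polar of the centered body. Translation by a vector in $(\lambda/2\delta)K_i^\circ$ changes $|\E f_i|$ by at most $\lambda/2$. By packing, $\{|\E f_i|>\lambda\}$ is covered by $O((\delta/\lambda)^3V|K_i|)$ translates of $K_i^\circ$. Normalize $K_1^\circ$ to be comparable to a unit ball. Then $K_2^\circ$ has width $O(e^{-d/2})$. So two translates of these bodies meet in volume $O(e^{-d/2}|K_1^\circ|)$.
\end{proof}

The following is a variant of Tao's covering lemma \cite{Tao}.

\begin{lemma}\label{lem:cluster}
Let $0<r_0<\dots<r_k$, with $r_{j+1}\ge100r_j$. Any $M$ points of a pseudometric space can be partitioned into $O(kM^{1/k})$ families of the following kind. For some $j<k$, the family consists of clusters of radius at most $3r_j$ whose centers are $r_{j+1}/2$-separated.
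\end{lemma}

\begin{proof}
Assign to each point $x$ an index $j<k$ with $\#B(x,r_{j+1})\le M^{1/k}\#B(x,r_j)$. Among the points with index $j$, take a maximal $3r_j$-separated set of centers. Order them by decreasing $\#B(x,r_j)$. These balls are disjoint, so each center has at most $M^{1/k}$ predecessors within distance $r_{j+1}/2$. Now color the centers greedily.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Fix $q_0<q_1<q$. Let $\delta=|F|$ and $\lambda=\delta/\Lambda$, and take the partition \eqref{eq:decomp}. Call $i\ge1$ \emph{active} at $x$ if $|\E f_i(x)|>\lambda/M$. Proposition~\ref{prop:loss}, with $R$ a power of $\Lambda$, gives
\[
 |\{|\E f_i|>\lambda/(2M)\}|\le\Lambda^{O(1)}\delta^{-s}.
\]
Let $r_0=C_1\log\Lambda$ with $C_1$ large. By Lemma~\ref{lem:shape}, outside a set of measure $O(\delta^{-s})$ we have $|\E f_0|\le\lambda$, and any two active indices satisfy $d(K_i,K_{i'})\le r_0$.

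Apply Lemma~\ref{lem:cluster} to the $K_i$, with $r_j=100^jr_0$ and $k$ large. Outside the exceptional set, each family has at most one cluster containing an active index.

The $K_i$ in a cluster $\mathcal S$ lie in translates of a single ellipsoid $K$ of volume at most $\Lambda^{C_k}\delta^s$. So the sets $F_i$, $i\in\mathcal S$, are $K$-thin. Apply Lemma~\ref{lem:thin}, and then apply Proposition~\ref{prop:loss} to the $O(1)$ ellipsoids of $W$. Take $L$ and $R$ to be large powers of $\Lambda$, depending on $k$. After a set of area at most $\lambda/M$ is deleted, $\bigcup_{i\in\mathcal S}F_i$ becomes a set $F_{\mathcal S}$ with
\[
 \norm{\E(f\mathbf 1_{F_{\mathcal S}})}_{q_1,\infty}^{q_1}\lesssim_k\Lambda^{1/k}|F_{\mathcal S}|^{q_1-s}.
\]
Outside the exceptional set,
\[
 |\E f|\le3\lambda+CkM^{1/k}\max_{\mathcal S}|\E(f\mathbf 1_{F_{\mathcal S}})| .
\]
The sets $F_{\mathcal S}$ are disjoint and $q_1-s>1$. Hence
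\[
 |\{|\E f|>4\lambda\}|\lesssim\delta^{-s}+\Lambda^{O(1/k)}\lambda^{-q_1}\delta^{q_1-s}\lesssim\Lambda^q\delta^{-s}
\]
for large $k$. This is \eqref{eq:RW}.
\end{proof}

\section{Taylor polynomials and small squares}\label{sec:taylor}

Let $s=s(\phi_0)$, and let $n_0$ be the order of vanishing of $\phi_0$. Taking $a=1$ in \eqref{eq:s} gives $s\ge1+n_0/2\ge2$. Since $\nu_{y,a}(\ell_1\ell_2\phi_0)\le a(n_0+2)$, $s$ is finite. If the Hessian of $\phi_0$ is singular at $0$, suitable linear coordinates and $a=3/2$ give $s\ge11/5$. So for $s=2$ the required estimate is the Stein--Tomas theorem, and we assume $s>2$ until Section~\ref{sec:nec}.

We first choose $N$ large. We then take a small square $U$ centered at the origin and assume that $\norm{\phi-\phi_0}_{C^{N+1}}$ is small. For now these choices may depend on $q$.

\subsection{Stability of Oberlin's condition}

\begin{proposition}\label{prop:oberlin}
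Let $N$ be large, and let $P_N$ be the Taylor polynomial of $\phi_0$ of degree $N$. There are a disc $\Omega$ centered at $0$ and a constant $A$ such that \eqref{eq:oberlin} holds for every $P$ of degree at most $N$ that is sufficiently close to $P_N$.
\end{proposition}

With the choices above, $U\Subset\Omega$, and the proposition applies to the Taylor polynomial of $\phi$ at any point of $U$.

\begin{proof}
\emph{1. Truncation.} We claim that $h(\ell_1\ell_2P_N)\le s$. Put $a_0=N/s-1$. For $a\le a_0$ we have $\nu_{y,a}(\ell_1\ell_2\phi_0)\le s(1+a)\le N$, so replacing $\phi_0$ by $P_N$ does not change this number. In particular, $\ell_1\ell_2P_N$ contains a monomial $y_1^iy_2^j$ with $i+a_0j\le s(1+a_0)$. Since $j$ is an integer and $a_0$ is large, $j\le s$. Hence $i+aj\le s(1+a)$ for all $a\ge a_0$, which proves the claim.

\medskip\noindent\emph{2. A bound with a logarithm.} We use the theorems of Varchenko \cite{Va} and Karpushkin \cite{Ka} in the following form; see also \cite[Section 1]{Gb}. Let $G_0$ be a real polynomial in two variables with $2\le h(G_0)\le s$. Then, on a fixed neighborhood of $0$,
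\[
 |\{|G|\le\tau\}|\lesssim\tau^{1/s}\log(2+1/\tau)
\]
for all $G$ of bounded degree close to $G_0$. By compactness, this is uniform over $G_0=\ell_1\ell_2P_N$ with $\ell_1,\ell_2$ orthonormal.

It suffices to consider boxes $K$ centered at a point of $\Gamma_P(\Omega)$, whose base has sides $b\le a\lesssim1$. Let $\ell_1,\ell_2$ be the coordinates along these sides, measured from the center. Then $|\ell_1\ell_2(P-\ell)|\lesssim|K|$ on $\Gamma_P^{-1}(K)$. If $|\nabla\ell|$ is below a small constant $\epsilon_0$ and $\Omega$ is small, we conclude that
\begin{equation}\label{eq:log}
 |\Omega\cap\Gamma_P^{-1}(K)|\lesssim|K|^{1/s}\log(2+1/|K|).
\end{equation}
We may arrange that $|\nabla P|\le\epsilon_0/2$ on $\Omega$. If $|\nabla\ell|\ge\epsilon_0$, the left side is then $O(\min\{1,ab,ad\})=O(\min\{1,|K|^{1/2}\})$. So \eqref{eq:log} holds in this case too.

\medskip\noindent\emph{3. Removal of the logarithm.} Slice $\Omega\cap\Gamma_P^{-1}(K)$ by the lines $\ell_1=u$. Let $M(V)$ be the supremum of $w|I|$ over all admissible $P$, all boxes with $|K|\le V$, and all intervals $I$ on which every slice has length at least $w$. The function $M$ is semialgebraic, so it is asymptotic to a multiple of a power of $V$ as $V\to0$. Thus \eqref{eq:log} implies $M(V)\lesssim V^{1/s}$.

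Fix a box $K$ whose $\ell_1$-side is $a$. Suppose that the slices have length at least $w$ for $u$ in a set of measure $\tau a$. This set is a union of $O(1)$ intervals. Restricting $K$ to the longest one gives $w\tau a\lesssim(\tau|K|)^{1/s}$. Integrating this bound for the decreasing rearrangement over $0<\tau<1$ proves \eqref{eq:oberlin}.
\end{proof}

\subsection{The estimate on a small square}

\begin{proposition}\label{prop:square}
Let $q>q_0$ and $\eta>0$, and let $N$ be large in terms of $q,\eta,\phi_0$. Let $Q\subset U$ be a square of side $O(\lambda^\eta)$, and let $P$ be the Taylor polynomial of $\phi$ at its center. Suppose that $|f|\le\mathbf 1_F$, $F\subset Q$, $|F|\le\delta\le1$ and $\lambda=\delta/\Lambda$.
\begin{itemize}
\item[(a)] Estimate \eqref{eq:RW} holds for $\E_\phi$ at the level $\lambda$.
\item[(b)] For large $\Lambda$, the partition \eqref{eq:decomp} exists with $\E=\E_\phi$, $\Gamma=\Gamma_P$, and a larger absolute constant $C$.
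\end{itemize}
\end{proposition}

\begin{proof}
On $Q$ we have $|\phi-P|\lesssim\lambda^{\eta N}$. Modulate $g$ and expand $e^{ix_3(\phi-P)}$ in a power series. Theorem~\ref{thm:poly} then gives
\begin{equation}\label{eq:local}
 \norm{\E_{\phi,Q}g}_{L^{q_1}(B)}\lesssim\norm g_{p_1},\qquad q_1=sp_1'>q_0,
\end{equation}
for every ball $B$ of radius at most $\lambda^{-\eta N}$. This includes $(p_1,q_1)=(2,2s)$. Also, some directional derivative of $\phi$ of order $n_0$ is bounded below on $U$. Van der Corput's lemma, or integration by parts when $|x_3|\ll|x|$, gives
\begin{equation}\label{eq:decay}
 \Big|\int_{Q'}e^{ix\cdot\Gamma_\phi}\Big|\lesssim|x|^{-1/n_0}\qquad\text{for every square }Q'\subset U .
\end{equation}

\medskip\noindent\emph{1. Few cubes matter.} Tile $\R^3$ by cubes of side $R_0=\lambda^{-3n_0}$, and split them into eight $R_0$-separated classes. Take finitely many cubes from one class. Let $S_i$ be their intersections with $\{|\E_\phi f|>\lambda\}$, and let $S=\bigcup S_i$. Dualize $\int_S|\E_\phi f|$ and apply the Cauchy--Schwarz inequality on $Q$. Using \eqref{eq:local} with $p_1=2$ for the diagonal terms and \eqref{eq:decay} for the others, we obtain
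\[
 \lambda^2|S|^2\lesssim\delta\sum_i|S_i|^{2-1/s}+\lambda^3|S|^2 .
\]
The last term can be absorbed. With $\sigma_i=\delta^s|S_i|$, this gives
\begin{equation}\label{eq:cubes}
 \sum_i\sigma_i\lesssim\Lambda^2\max_i\sigma_i^{1-1/s}.
\end{equation}
If the level set has measure greater than $\delta^{-s}/\Lambda$, then some $\sigma_i\gtrsim\Lambda^{-6}$. On that cube, $\E_\phi f$ is within $\lambda/2$ of a translate of $\E_P\tilde f$, where $\tilde f$ is $f$ times a unimodular function. Proposition~\ref{prop:inverse} applies to $\tilde f$, with $\Lambda^7$ in place of $\Lambda$. Iteration proves (b).

For (a), take $\delta=|F|$. By \eqref{eq:cubes}, $\sum\sigma_i\lesssim\Lambda^{2s}$, and the cubes with $\sigma_i\le\Lambda^{-4}$ contribute $O(\delta^{-s})$ to the level set. There remain $M\lesssim\Lambda^{2s+4}$ cubes.

\medskip\noindent\emph{2. Sparse families.} Apply Lemma~\ref{lem:cluster} to their centers, with radii $R_{j+1}=R_j^{C_1}$, where $C_1=C_1(s,n_0)$ is large. The cubes of one family lie in balls $B(x_i,5R_j)$ with $|x_i-x_{i'}|\ge R_{j+1}/2$. Partition $Q$ into squares $Q'$ of side comparable to $R_j^{-2}$. This is possible because $|Q|\ge\lambda$ when the level set is nonempty. On each $Q'$, let $g_i$ be the average of $fe^{ix_i\cdot\Gamma_\phi}$ over $Q'$. Then
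\[
 |\E_\phi f(x_i+y)-\E_\phi g_i(y)|\le C/R_j\le\lambda/2\qquad(|y|\le5R_j).
\]
By \eqref{eq:decay}, the Gram matrix of the functions $e^{ix_i\cdot\Gamma_\phi}$, for normalized measure on $Q'$, has off-diagonal entries at most $1/M$. Hence $\sum_i|g_i|^2\le2|F\cap Q'|/|Q'|$ on $Q'$.

Choose $q_0<q_1<\min\{q,2s\}$, so that $2<p_1<q_1$. Since $|g_i|\le1$, we get $\sum_i\norm{g_i}_{p_1}^{q_1}\lesssim\delta^{q_1/p_1}$. By \eqref{eq:local}, the family contributes $O(\Lambda^{q_1}\delta^{-s})$ to the level set. Choose $k$ so that the number of families is $O(\Lambda^{q-q_1})$, and then $N$ so that $5R_k\le\lambda^{-\eta N}$. This proves (a).
\end{proof}

\section{Proof of the stability theorem}\label{sec:global}

We now prove \eqref{eq:RW} for $\E=\E_{\phi,U}$. In this section
\[
 n=\lceil s\rceil-1\ge2,\qquad \delta=|F|,\qquad \lambda=\delta/\Lambda .
\]
Divisibility refers to Taylor series at the origin. We shall use the following fact.
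\begin{itemize}
\item[$(*)$] Suppose that $g$ is irreducible in $\mathbb C[[\xi]]$ and $g^k$ divides $\phi_0$. Then $s\ge k$. Moreover $s\ge k+1$, unless $g=0$ is a real smooth formal curve which is not a line.
\end{itemize}
Indeed, if the curve is singular or not real, then $n_0\ge2k$ and $s\ge k+1$. Otherwise take $y_2$ with Taylor series $g$ in \eqref{eq:s}, and let $a\to\infty$. For a line, also take $\ell_2=g$.

\subsection{Two lemmas on derivatives}

\begin{lemma}\label{lem:discs}
Let $g=(g_1,\dots,g_l)$ be smooth, and suppose that the Taylor series of the $g_i$ have no common factor. There are $c_1\in(0,1)$ and $N_1$ such that the following holds if $U$ is small and $\tilde g$ is close to $g$ in $C^{N_1}$. For every $\tau\in(0,1)$, the set $\{\xi\in U:|\tilde g|\le\tau\}$ is covered by $O(1)$ discs of radius $O(\tau^{c_1})$.
\end{lemma}

\begin{proof}
The Taylor series generate an ideal of finite codimension, which contains $\xi_1^M$ and $\xi_2^M$ for some $M$. Let $X$ consist of $k=M^2+1$ points of the set, at mutual distances at least $d$. Give $\R^X$ the quotient norm induced by the polynomials of degree less than $k$ in each variable, with the $\ell^1$ norm on coefficients. Newton interpolation on a grid and Lagrange interpolation give, respectively,
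\[
 \norm{u|_X}\le C_k\norm u_{C^{2k}(U)},\qquad \norm{u|_X}\le C_kd^{-k}\max_X|u| .
\]
Each of our monomials that is divisible by $\xi_1^M$ or $\xi_2^M$ equals $\sum a_i\tilde g_i+u$, with fixed polynomials $a_i$ and with $\norm u_{C^{2k}(U)}$ small. If $\tau d^{-k}$ is small, all such monomials have norm at most $1/2$. The other $M^2$ monomials would then span $\R^X$, which is impossible. Hence $d\lesssim\tau^{1/k}$, and a maximal separated set gives the covering.
\end{proof}

\begin{lemma}\label{lem:jets}
For each $J$ there is $c=c(s,J)>0$ with the following property. Let $P$ have degree at most $N$. Let $K=\{\xi\in\mathcal R,\ |\xi_3-\ell(\xi)|\le d\}$ be a box with $|K|\le\delta^{s-c}$. Suppose that $\mathcal R$ has sides $b\le a\lesssim1$, the longer in direction $e$. Put $\psi_{ij}=\partial_e^i\partial_{e^\perp}^j(P-\ell)$. Outside a set of area $O(\delta^{1+c})$, the points of $\Gamma_P^{-1}(K)$ satisfy
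\begin{equation}\label{eq:jets}
 |\psi_{ij}|\le\delta^c\qquad(1\le i+j\le n,\ j<n).
\end{equation}
If $s=n+1$, they satisfy in addition one of the conditions
\[
 \textup{(i)}\quad|\psi_{0n}|\le\delta^c;\qquad\qquad
 \textup{(ii)}\quad|\psi_{ij}|\le\delta^c\quad(i\le J,\ j<n).
\]
\end{lemma}

\begin{proof}
We may assume $ab\ge\delta^{1+c}$, so that $d\le\delta^{s-1-2c}$. A polynomial $g$ of bounded degree in one variable satisfies
\begin{equation}\label{eq:vdc}
 |\{|g|\le d,\ |g^{(k)}|>\tau\}|\lesssim(d/\tau)^{1/k}.
\end{equation}
Let $X_{ij}(\tau)=\Gamma_P^{-1}(K)\cap\{|\psi_{ij}|>\tau\}$. Rescale $\mathcal R$ to a square, and write a mixed derivative as a combination of pure directional derivatives. Then \eqref{eq:vdc} gives
\[
 |X_{ij}(\tau)|^{i+j}\lesssim da^jb^i/\tau .
\]
For $i+j\le n-1$ we use $da^jb^i\lesssim\delta^{s-1-2c}$. For $i+j=n$ and $i\ge1$ we use $da^jb^i\lesssim abd\le\delta^{s-c}$. Since $s>n$, this proves \eqref{eq:jets} for small $c$.

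Let $s=n+1$. If $|X_{0n}(\delta^c)|\le\delta^{1+c}$, we have (i). Otherwise $\delta^{n(1+c)+c}\lesssim da\le\delta^{s-c}/b$, so $b\lesssim\delta^{1-(n+2)c}$. The bounds above also show that $|\psi_{0j}|\le\delta^{1/2}$ for $j<n$, outside a set of area $O(\delta^{1+c})$. Apply \eqref{eq:vdc} on lines parallel to $e$. For $1\le i\le J$, the part of $\mathcal R$ where $|\psi_{0j}|\le\delta^{1/2}$ and $|\psi_{ij}|>\delta^{1/4}$ has area $O(b\delta^{1/(4J)})$. This is $O(\delta^{1+c})$ for small $c$, and (ii) follows.
\end{proof}

Let $\mathcal L$ be the finite set of unit vectors $e$ such that $(\xi\cdot e^\perp)^n$ divides $\phi_0$. By the Hilbert basis theorem, we can fix $J\ge2n$ so that $\mathcal L$ is defined by the equations
\begin{equation}\label{eq:J}
 \partial_e^i\partial_{e^\perp}^j\phi_0(0)=0\qquad(i\le J,\ j<n,\ i+j\ge2).
\end{equation}
This fixes $c$. The number $\eta>0$ below is small in terms of $c$ and the exponents from Lemma~\ref{lem:discs}, so it depends only on $\phi_0$. The degree $N$ is chosen after $\eta$.

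\subsection{Reduction to boxes}

Suppose first that $\Lambda\ge\delta^{-\eta}$, so that $\lambda\ge\Lambda^{-1-1/\eta}$. Partition $U$ into $O(\lambda^{-2\eta'})$ squares of side at most $\lambda^{\eta'}$. Apply Proposition~\ref{prop:square}(a) to each, with an exponent $q_1\in(q_0,q)$. The level set has measure $\lesssim\lambda^{-O(\eta')}\Lambda^{q_1}\delta^{-s}$. For small $\eta'$ this gives \eqref{eq:RW}.

From now on $\Lambda<\delta^{-\eta}$; in particular, $\delta$ is small. It suffices to bound $|\{|\E f|>C\lambda\}|$. We may therefore split $F$ into $O(1)$ parts, discard an area $O(\lambda)$ from $F$, and ignore a volume $O(\delta^{-s})$ in $\R^3$.

Partition $U$ into squares $Q$ of side comparable to $\delta^\eta$. On each, let $P=P_Q$ be the Taylor polynomial. For large $N$ we have $\norm{\phi-P}_{C^{J+n}(Q)}\le\delta^{s+1}$. Apply Proposition~\ref{prop:square}(b) on each square, with $\delta^{-4\eta}$ in place of $\Lambda$. The sum of the remainders contributes at most $\lambda$ outside a set of volume $O(\delta^{-s})$, so we discard them.

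There remain $M\le\delta^{-O(\eta)}$ disjoint sets $F_i$, each contained in one square. Intersect the corresponding ellipsoids with $U\times\R$ and enclose them in boxes. Increasing the heights, we obtain boxes $K_i$ with bounded bases and a common volume $\delta^{s-O(\eta)}\ge\delta^s$, which contain both $\Gamma_P(F_i)$ and $\Gamma_\phi(F_i)$. Here and below, the constants in $O(\eta)$ depend only on $s$.

\subsection{The case when $s$ is not an integer}

For every $e$, the series $\partial_e^i\partial_{e^\perp}^j\phi_0$, with $1\le i+j\le n$ and $j<n$, have no common factor. To see this, let $g$ be an irreducible common factor. Then $\phi_0$ is constant on the branch $g=0$, hence zero there, and so $g^n$ divides $\phi_0$. Since $s<n+1$, $(*)$ shows that $g^{n+1}$ does not divide $\phi_0$, and that $g=0$ is not a line. But $\partial_e^n\phi_0\equiv n!\,(\phi_0/g^n)(\partial_eg)^n$ modulo $g$. So $g$ divides $\partial_eg$, and $g=0$ is the line in direction $e$. This is a contradiction.

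Call $i$ active at $x$ if $|\E(f\mathbf 1_{F_i})(x)|>\lambda/M$. Use Lemma~\ref{lem:shape} and Proposition~\ref{prop:square}(a) with exponent $2s$. They give $r_0=O(\eta)\log(1/\delta)$ such that, outside a set of volume $\delta^{-s}$, any two active indices satisfy $d(K_i,K_j)\le r_0$. The same $r_0$ works if the $F_i$ are replaced by subsets.

If $d(K_i,K_j)\le r_0$, then $K_j$ lies in a translate of $e^{r_0}K_i$. Truncate the base of this translate to bounded size and apply Lemma~\ref{lem:jets} to it. Delete the exceptional set from $F_j$, for all such pairs. The total area deleted is $O(M^2\delta^{1+c})\le\lambda$.

Now fix $i$, and let $e,\ell$ be the data of $K_i$. All the $F_j$ with $d(K_i,K_j)\le r_0$ lie in the set where the derivatives of $\phi-\ell$ listed in \eqref{eq:jets} are $O(\delta^c)$. If this set is nonempty, then $\nabla\ell$ is small. Lemma~\ref{lem:discs} applies, uniformly in $e$ by compactness. For small $\eta$, the set therefore meets only $O(1)$ squares $Q$.

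Thus, outside the exceptional set, the active indices belong to $O(1)$ squares. For the remaining function $f$ this gives $|\E f|\le\lambda+C\max_Q|\E(f\mathbf 1_Q)|$. By Proposition~\ref{prop:square}(a),
\[
 |\{|\E f|>2\lambda\}|\lesssim\delta^{-s}+\lambda^{-q}\sum_Q|F\cap Q|^{q-s}\lesssim\lambda^{-q}\delta^{q-s}.
\]

\subsection{The integer case: straight roots}

Let $s=n+1$. Apply Lemma~\ref{lem:jets} to each $K_i$ and discard the exceptional sets. Every remaining point satisfies \eqref{eq:jets} and one of (i), (ii), with $\phi$ in place of $P$ and up to constants. Any part of $F$ contained in $O(1)$ discs of radius $\delta^\eta$ is handled by Proposition~\ref{prop:square}(a).

Consider the points of type (ii). By \eqref{eq:J} and compactness, their directions $e$ are close to $\mathcal L$. We treat the elements of $\mathcal L$ separately. After a rotation, $\xi_2^n$ divides $\phi_0$, and $e$ is parallel to $(1,\tau)$ with $\tau$ small. Let $k$ be the order of vanishing of $\partial_2^n\phi_0(\xi_1,0)$. Then $k\le n$. Otherwise the weight $a=n+1$ would give $\nu_{\xi,a}(\xi_1\xi_2\phi_0)\ge s(1+a)+1$.

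If $k=0$, Proposition~\ref{prop:straight} applies to all of $U$. Let $k\ge1$, and put $D_\tau=\partial_1+\tau\partial_2$. By (ii),
\[
 \Psi(\xi_1,\xi_2,\tau):=\big(D_\tau^k\partial_2^{n-1}\phi,\ D_\tau^{k+1}\partial_2^{n-1}\phi\big)=O(\delta^c).
\]
For $\phi=\phi_0$, the function $\Psi(\xi_1,0,0)$ is flat. Its Jacobian matrix in $(\xi_2,\tau)$ at the origin is triangular, with diagonal entries $c_0$ and $(k+1)c_0$, where $c_0=\partial_1^k\partial_2^n\phi_0(0)\ne0$. By the implicit function theorem, our points satisfy $|\xi_2-\theta(\xi_1)|\lesssim\delta^c$, where $\theta$ is $C^k$-close to a flat function.

It follows that $\sigma(u)=\partial_2^n\phi(u,\theta(u))$ satisfies $|\sigma^{(k)}|\gtrsim1$. Hence $|\{|\sigma|\le t\}|\lesssim t^{1/n}$ for all $t>0$. Proposition~\ref{prop:straight} applies to the part where $|\sigma(\xi_1)|\ge C\delta^c$. The rest lies in $O(1)$ discs of radius $O(\delta^{c/n})$.

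\subsection{The integer case: curved roots}

The points of type (i) satisfy
\[
 H:=\max_{2\le|\beta|\le s-1}|\partial^\beta\phi|\lesssim\delta^c .
\]
If the corresponding derivatives of $\phi_0$ have no common factor, Lemma~\ref{lem:discs} finishes the proof. Otherwise the $s$-th power of a common irreducible factor divides $\phi_0$. The factor is unique, because $n_0<2s$. By $(*)$ it has multiplicity exactly $s$. After a rotation it is $\xi_2-\theta_0(\xi_1)$, where the real series $\theta_0$ has finite order $m\ge2$. Let $k$ be the order of $\partial_2^s\phi_0(\xi_1,\theta_0(\xi_1))$. Taking $y=(\xi_1,\xi_2-\theta_0)$ and $a$ large in \eqref{eq:s} gives
\begin{equation}\label{eq:km}
 k+m+1\le s .
\end{equation}
Put $g=\partial_2^{s-1}\phi$ and, with subscripts denoting derivatives,
\[
 \omega=g_2\,(g_2^2g_{11}-2g_1g_2g_{12}+g_1^2g_{22}).
\]
On a zero curve $\xi_2=\theta(\xi_1)$ of $g$ we have $\omega=-g_2^4\theta''$. So for $\phi_0$, the series $\omega$ has finite order $4k+m-2$ on the branch. If this order is zero, $U$ lies in a single strip to which Proposition~\ref{prop:curved} applies. We may therefore assume that $\omega$ is small on $U$, and that $s\ge4$ by \eqref{eq:km}.

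By Lemma~\ref{lem:discs}, the set $\{\xi\in U:H+|\omega|\le\tau\}$ is covered by $O(1)$ discs of radius $O(\tau^{c_1})$. Let $C_0=12s+5$. The covering disposes of the points with $|\omega|\le\delta^{c/(2C_0)}$. The other points lie in the sets
\[
 Y_t=\{\xi\in U:\ H\le t^{C_0},\ t^2<|\omega|\le t\},\qquad t=2^{-2^j},
\]
where only small $t$ occur. We shall cover these sets by strips.

Cover $Y_t$ by $O(1)$ discs of radius comparable to $t^{c_1}$, centered in $U$, and fix one of them. Its triple lies in the disc $\Omega$ of Proposition~\ref{prop:oberlin}. On the triple, the Taylor polynomial $P$ at the center satisfies $\norm{\phi-P}_{C^{s+1}}\le t^{C_0}$, provided $N$ is large. Define $g_P,\omega_P,H_P$ from $P$. On $Y_t$ we have $|g_2|\gtrsim|\omega|>t^2$. So each point of $Y_t$ in the disc lies vertically within $O(t^{C_0-2})$ of the semialgebraic curve
\[
 \mathcal C=\{g_P=0,\ |\omega_P|>t^2/2,\ H_P<t^{C_0-3}\},
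\]
taken inside the doubled disc. This curve consists of $O(1)$ graphs $\xi_2=\theta_P(\xi_1)$. On them, $\sigma=|\partial_2^sP|$ and $\kappa=|\theta_P''|=|\omega_P|/\sigma^4$ satisfy
\[
 \sigma\gtrsim t^2,\qquad\kappa\gtrsim t^2,\qquad\sigma\kappa\gtrsim t^2,\qquad|\theta_P'|\lesssim t^{-2}.
\]
Cut the graphs at $O(1)$ points so that $\sigma$ and $\kappa$ are nearly constant on Whitney intervals. Keep the Whitney intervals of length at least $t^5$. Cover the rest by $O(1)$ intervals of length $t^5$. Over these, the zero curve of $g_P$ continues and moves by $O(t^3)$, so $\sigma$ and $\kappa$ are again nearly constant.

Every interval $I$ obtained in this way satisfies
\begin{equation}\label{eq:length}
 |I|^{s-3}\lesssim\sigma\kappa .
\end{equation}
For $|I|=t^5$ this is clear, since $s\ge4$. Otherwise the arc over $I$ lies in $\mathcal C$ and has length $O(1)$. Let $\ell$ be the tangent affine function of $P$ at one of its points. Integrating the Hessian along the arc shows that $P-\ell$ and its gradient are $O(t^{C_0-3})$ there. Put $w=t^{12}\lesssim\kappa|I|^2$. On the strip $\{\xi_1\in I,\ |\xi_2-\theta_P|\le w\}$, Taylor's formula gives
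\[
 |P-\ell|\lesssim t^{C_0-3}+\sigma w^s\lesssim\sigma w^s .
\]
By Proposition~\ref{prop:oberlin}, $(|I|w)^s\lesssim|I|\cdot\kappa|I|^2\cdot\sigma w^s$. This is \eqref{eq:length}.

Over $I$, the function $g$ has a zero curve $\theta$ within $O(t^{C_0-2})$ of $\theta_P$, and $|\theta''|=|\omega|/g_2^4\approx\kappa$. On the strip $\{\xi_1\in I,\ |\xi_2-\theta|\le t^3\}$ we have $|\partial_2^s\phi|\approx\sigma$. These strips cover $Y_t$. For each $t$ there are $O(1)$ intervals of each dyadic length. Since $t^5\le|I|\lesssim t^{c_1}$, each dyadic length occurs for $O(1)$ values of $t$. Proposition~\ref{prop:curved} therefore applies to the union of all the strips. This completes the proof of \eqref{eq:RW}.

Interpolation and H\"older's inequality now give \eqref{eq:main} in the range \eqref{eq:range}, on a neighborhood which so far may depend on $p$ and $q$.

\section{Necessary conditions and the restriction height}\label{sec:nec}

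\subsection{Necessary conditions}

Let $f$ be the indicator of $\{|y_1|\le r,\ |y_2|\le r^a\}$, and write $\nu=\nu_{y,a}$. On this set, $|\ell_i|\lesssim r^{\nu(\ell_i)}$ and $|\phi_0|\lesssim r^{\nu(\phi_0)}$. So $|\E_{\phi_0}f|\gtrsim r^{1+a}$ on a parallelepiped of volume $\gtrsim r^{-\nu(\ell_1\ell_2\phi_0)}$. Letting $r\to0$ in \eqref{eq:main} gives
\[
 \frac{1+a}{p'}\ge\frac{\nu(\ell_1\ell_2\phi_0)}q .
\]
Taking the supremum proves $q\ge sp'$.

\subsection{A neighborhood independent of the exponents}

The $L^2\to L^{2s}$ estimate holds for $\phi_0$ on some neighborhood $U_1$, on which $\phi_0$ is of finite type. For $\xi\in U_1$, define $s(\phi_0,\xi)$ by translating $\xi$ to the origin and subtracting the tangent plane. The necessary condition gives $s(\phi_0,\xi)\le s$. Fix a neighborhood $U\Subset U_1$ of the origin. Given exponents satisfying \eqref{eq:range}, the local result applies at every point of $\overline U$. A finite covering gives \eqref{eq:main} on $U$.

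\subsection{Identification of the exponent}

We have shown that $2s(\phi)$ is the critical $L^2$ extension exponent of every smooth $\phi$ of finite type. Factor the Taylor series of $\phi_0$ into a unit and powers of distinct irreducible real series. Realize each factor as a smooth function by Borel's theorem, and let $\phi_1$ be the resulting product. Every real Puiseux root of $\phi_0$ is a simple root of exactly one factor. By the implicit function theorem, it is the expansion of a true root of that factor. Thus $\phi_1$ satisfies Condition (R) whenever that condition is relevant. By \cite[Theorems 1.1, 1.7 and 1.8]{IMI} and \cite{IMbook}, its critical exponent is $2h^r(\phi_1)+2$. Both $s$ and $h^r$ depend only on the Taylor series, so $s(\phi_0)=h^r(\phi_0)+1$. This completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
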